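# Approximating Multicut in Graphs of Bounded Treewidth and in Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the best approximation ratio for Multicut in graphs of fixed treewidth $r$ is $(\log^* r)^{\Theta(1)}$, where the lower bound assumes the Unique Games Conjecture. The algorithm is unconditional, runs in fixed-parameter time, and extends to all graphs excluding a fixed minor. Earlier algorithms round the flow relaxation and cannot beat its $\Theta(\log r)$ integrality gap; ours rounds a Sherali–Adams relaxation.

## 1 Introduction

Multicut is the natural extension of the minimum cut problem to many source–sink pairs. Its standard relaxation is dual to maximum multicommodity flow, and rounding that relaxation has motivated much of the theory of low-diameter decompositions. In general graphs the problem has a logarithmic approximation [GVY96], and under the Unique Games Conjecture (UGC) [Kho02] it has no constant one [CKKRS06, KV05].

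For graphs of treewidth $r$, the best known ratio is $O(\log r)$ [FIKMZ23], even if the running time may depend arbitrarily on $r$. The related Sparsest Cut problem is better understood. A line of work started by Chlamtáč, Krauthgamer and Raghavendra [CKR10] led to a 2-approximation for every fixed treewidth [GTW13, CMV22]. Does Multicut also admit a ratio independent of the treewidth, and can the logarithmic bound be beaten at all? We answer both questions.

**Problem definition.** The input is an undirected graph $G=(V,E)$, capacities $\mathrm{cap}:E\to\mathbb Q_{\ge0}$, and a set of *demand pairs* of distinct vertices. A partition of a subset of $V$ is *feasible* if no part contains a demand pair. We seek a feasible partition of $V$ that minimizes the capacity of the edges between different parts, and write $\mathrm{OPT}$ for the minimum. The demand pairs are unrestricted throughout.

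**Treewidth, treedepth and minors.** An *elimination forest* of a graph is a rooted forest on its vertices in which every edge of the graph joins an ancestor to a descendant. Its *depth* is the largest number of vertices on a path from a root, and the least possible depth is the *treedepth*. A graph of treedepth $r$ has treewidth below $r$, and a graph of treewidth $r$ has no $K_{r+2}$ minor. We write $\log^*x$ for the number of times $\log_2$ must be applied to $x$ to reach a value at most 1.

### 1.1 Results

**Theorem 1.1.** *Let $h\ge5$. There is a randomized algorithm that, given an instance $I$ of Multicut on a $K_h$-minor-free graph, returns a feasible partition of expected cost*
$$O\big((\log^*h)^{3/2}(\log\log^*h)^2\big)\cdot\mathrm{OPT}.$$
*Its expected running time is $f(h)\,|I|^{O(1)}$ for a computable function $f$.*

**Theorem 1.2.** *Assume the UGC. There is a constant $c>0$ such that for every sufficiently large fixed $r$, it is NP-hard to approximate Multicut within $c\sqrt{\log^*r}$ on graphs of treedepth at most $r$.*

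Thus, if the UGC holds and $\mathrm{NP}\not\subseteq\mathrm{BPP}$, no constant ratio works for all treewidths. The optimal ratio is then polynomially related to the iterated logarithm of the parameter, whether the parameter is treedepth, treewidth or the size of an excluded minor. Table 1 compares these bounds with earlier ones.

| Bound | Graphs | Ratio | Based on | Reference |
|---|---|---|---|---|
| upper | trees | $2$ | flow LP | [GVY97] |
| upper | treewidth $r$ | $O(\log r)$ | flow LP | [FIKMZ23] |
| upper | no $K_h$ minor | $O(\log h)$ | flow LP | [CF25] |
| upper | no $K_h$ minor | $(\log^*h)^{3/2+o(1)}$ | lifted LP | Theorem 1.1 |
| lower | stars | $2-\varepsilon$ | UGC | [GVY97, KR08] |
| lower | treedepth $r$ | $\Omega(\sqrt{\log^*r})$ | UGC | Theorem 1.2 |

*Table 1: Approximability of Multicut. The flow-based algorithms have no factor $f(h)$ in their running time.*

**Techniques.** The starting point is the method of [CKR10]. It reads a Sherali–Adams solution [SA90] as a random process running down a tree, and analyzes the process through the variance of a conditional probability, which changes monotonically along each path. In [CKR10] this potential pays for a cut in an auxiliary flow graph. We use it to tell each vertex how far down the tree to condition. The increments of the potential form a measure on depths, and nearby vertices have similar measures. It remains to choose a depth from each measure so that neighbors usually agree. That selection problem is the source of the iterated logarithm in both theorems.

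### 1.2 The flow–multicut gap

For $K_h$-minor-free graphs, the integrality gap of the flow relaxation was bounded by $O(h^3)$ in [KPR93, TV93], by $O(h)$ in [AGGNT19], and by $O(\log h)$ by Conroy and Filtser [CF25]. Expanders show that the last bound is tight. Our analysis shows that a number of Sherali–Adams levels depending only on $h$ reduces the gap to the ratio in Theorem 1.1. We still use a low-diameter decomposition, but we pay for only a small fraction of the edges it cuts.

### 1.3 Related work

**Hierarchies and treewidth.** For Sparsest Cut, Gupta, Talwar and Witmer [GTW13] obtained ratio 2 by conditioning on entire root paths, and proved hardness by composing instances recursively. Fixed-parameter algorithms with constant ratio appear in [CMV22, CKM+24]. Conditioning to reduce variance is also the basis of correlation rounding [BRS11]. Our algorithm uses the repeated sampling of Kleinberg and Tardos [KT02], the round-or-cut method [CFLP00], and the fractional treedepth-fragility of Dvořák [Dvo16, DS20].

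**Interior points.** Finding a point between the minimum and maximum of a data set is a basic task in differential privacy. Its sample complexity is governed by the iterated logarithm of the domain size [BNSV15]. The folding step in Section 5 adapts the TreeLog recursion of Kaplan, Ligett, Mansour, Naor and Stemmer [KLMNS20]; see also [CLNSS23]. We need a different guarantee, namely a Lipschitz bound in an ambient metric in which the data are only coarsely continuous. The use of Ramsey's theorem in Section 6 is inspired by [ALMM19].

### 1.4 Discussion and further questions

Our bounds leave three questions.

1. What is the correct exponent of $\log^*r$? We show only that it lies between $1/2$ and $3/2$.
2. Is a ratio $o(\log r)$ possible in time $2^{O(r)}|I|^{O(1)}$? Our function $f$ is much larger.
3. Does Theorem 1.2 have a proof that avoids unique games? A proof of the UGC was announced by OpenAI in 2026; we do not rely on it.

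## 2 Technical Overview

A Sherali–Adams solution gives, for every small set of vertices, a distribution over its feasible partitions. The *LP distance* $d(u,v)$ is the probability that $u$ and $v$ are separated.

**Example: one list of centers.** Suppose every vertex is close in $d$ to a member of a small set $Z$. Sample a partition of $Z$ and a threshold $\theta\in[1/2,1]$. Attach $v$ to a part $C$ if, given the sample, $v$ joins $C$ with probability more than $\theta$. The two ends of a demand pair cannot attach to the same part. Each vertex attaches with constant probability, and the ends of an edge $uv$ are treated differently with probability $O(d(u,v))$. Repeating the experiment gives a constant approximation, where rounding the flow LP could lose $\log|Z|$.

**Intuition.** In a minor-free graph, after a cheap deletion, the centers can be arranged in a forest whose depth $D$ depends only on $h$. Each vertex is close to the last center on its root path. The experiment above works whenever the vertices involved condition on the same list. So each vertex must choose a prefix of its path that is long enough to predict its part, and adjacent vertices must usually choose the same prefix.

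The potential identifies an interval of acceptable lengths for each vertex. To select from these intervals, we repeatedly fold the set of lengths into a set of logarithmic size, and then undo the folds one at a time. There are about $\log^*D$ folds, and $\log^*D\le\log^*h+O(1)$.

For the lower bound, we show that some loss in this selection is unavoidable when the vertices are weighted majority functions. We then build instances in which every multicut encodes such a selection.

## 3 The Algorithm

Fix a large absolute constant $c_0$, and set
$$t=\log^*h+c_0,\qquad \tau=\frac1{10(t+1)}.$$
Let $\delta\le1/8$ be the largest power of $1/2$ with $18\,\delta\ln(1/\delta)\le\tau/4$. Then $1/\delta=O(t\log t)$ and $\delta\le1/40$. Define also
$$N_0=3,\qquad N_{i+1}=2^{N_i-1}.$$
By induction, $N_i$ exceeds a tower of $i$ twos by at least 2. Hence $\log^*D\le t$ implies $D<N_t$.

### 3.1 A lifted relaxation along a forest

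For a pseudometric $d$ on $V$, let $\mathrm{vol}(d)=\sum_{uv\in E}\mathrm{cap}(uv)\,d(u,v)$. The next two lemmas combine known tools and are proved in Appendix A.

**Lemma 3.1.** *Given $d$, one can find a partition of $V$ into clusters of $d$-diameter at most $\delta$, a set of discarded clusters, and a rooted forest $T$ on the other (retained) clusters, such that:*

1. *the edges leaving discarded clusters have total capacity at most $\mathrm{vol}(d)$;*
2. *if an edge joins two retained clusters, then one is an ancestor of the other;*
3. *$T$ has depth less than $N_t$.*

*The expected time is polynomial, up to a factor depending on $h$.*

Choose an arbitrary *center* in each retained cluster. For a node $a$ of $T$, let $Z_a$ list the centers on the path from the root to $a$, in that order. For a vertex $v$ in cluster $a$, put $Z(v)=Z_a$, and let $\ell(v)$ be the length of this list.

We write $u\sim v$ when $u$ and $v$ lie in the same part of a partition. A *lift of $d$ along $T$* consists of a distribution $P_U$ over feasible partitions of $U$, for every $U$ contained in a set of the form $Z_a\cup\{u,v\}$, such that:

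- if $U'\subseteq U$, then restricting a sample of $P_U$ to $U'$ gives $P_{U'}$;
- $\Pr[u\not\sim v]=d(u,v)$ under $P_{\{u,v\}}$.

These are some of the Sherali–Adams constraints for sets of size at most $N_t+1$. They form a linear system of size $f(h)|V|^{O(1)}$.

**Lemma 3.2.** *In expected time $f(h)|I|^{O(1)}$ one can find a pseudometric $d$, a decomposition as in Lemma 3.1, and a lift of $d$ along $T$, such that $\mathrm{vol}(d)\le2\,\mathrm{OPT}$ and every demand pair is at distance 1.*

### 3.2 Rounding the relaxation

We use the following observation from [KT02] twice.

**Lemma 3.3 (repeated sampling).** *Suppose a random partial labeling labels each point with probability at least $p>0$. Let $q(x,y)$ be the probability that it labels exactly one of $x,y$, or gives them different labels. Repeat it independently, and assign to each point the first round in which it is labeled, together with that label. Then $x$ and $y$ receive different assignments with probability at most $q(x,y)/p$.*

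*Proof.* The outcome is decided in the first round that labels $x$ or $y$. That round is distributed as a single round conditioned on an event of probability at least $p$. ∎

Let $Z=Z_a=(z_1,\dots,z_\ell)$, and let $\pi_j$ be the random partition of $\{z_1,\dots,z_j\}$. For any vertex $v$, define the potential
$$\varphi^Z_v(j)=\mathbb E\sum_{C\in\pi_j}\Pr[v\sim C\mid\pi_j]^2,\qquad \varphi_v^Z(0)=0 .$$
Here $v\sim C$ means that $v$ is in the same part as the members of $C$. The potential measures how well $\pi_j$ predicts the part of $v$. For retained $v$, write $\varphi_v=\varphi_v^{Z(v)}$. Sections 4 and 5 prove the main lemma.

**Lemma 3.4.** *One can sample integers $J(v)\in\{1,\dots,\ell(v)\}$ for the retained vertices so that $\varphi_v(J(v))>3/4$ always, and for every edge $uv$ between retained vertices,*
$$\Pr[J(u)\ne J(v)]\le O(t^{3/2}\log^2t)\cdot d(u,v).$$
*The expected time is $f(h)|I|^{O(1)}$.*

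> **Algorithm MC-Round**
>
> 1. Output each discarded cluster as a part.
> 2. Sample $J$ by Lemma 3.4. For each node $a$, let $V_a$ be the set of retained vertices $v$ whose root path has $a$ as its $J(v)$-th node.
> 3. Partition each $V_a$ by repeated sampling of the following round. Draw $\pi$ from $P_{Z_a}$ and, independently, $\theta$ uniformly from $[1/2,1]$. Give $v\in V_a$ the label $C\in\pi$ if $\Pr[v\sim C\mid\pi]>\theta$.

*Proof of Theorem 1.1.* Run MC-Round on the output of Lemma 3.2. Write $p_C(v)=\Pr[v\sim C\mid\pi]$. These numbers sum to at most 1 over $C$, so a round gives each vertex at most one label.

The output is feasible. A discarded cluster has diameter below 1 and so contains no demand pair. If $\{u,v\}\subseteq V_a$ is a demand pair, then the events $u\sim C$ and $v\sim C$ are disjoint under $P_{Z_a\cup\{u,v\}}$. Hence $p_C(u)+p_C(v)\le1$, and no round gives $u$ and $v$ the same label.

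Step 1 costs at most $\mathrm{vol}(d)$. If $uv$ is an edge between retained vertices, then one of $Z(u),Z(v)$ is a prefix of the other. So $J(u)=J(v)$ places both ends in the same $V_a$, and Step 2 has expected cost $O(t^{3/2}\log^2t)\,\mathrm{vol}(d)$.

In Step 3 we have $\max_Cp_C(v)\ge\sum_Cp_C(v)^2$. A round therefore labels $v$ with probability at least $2(\varphi_v(J(v))-1/2)\ge1/2$. It treats $u$ and $v$ differently with probability at most
$$2\,\mathbb E\sum_C|p_C(u)-p_C(v)|\le4\,d(u,v).$$
By Lemma 3.3, Step 3 has expected cost at most $8\,\mathrm{vol}(d)$. ∎

## 4 The Potential as a Measure on Depths

This section reduces Lemma 3.4 to a selection theorem about measures on a line. A *measure* is a nonnegative vector $\nu$ indexed by integers, and $|\nu|$ is its total mass. Let
$$\mu_v^Z(j)=\varphi^Z_v(j)-\varphi_v^Z(j-1)\qquad(1\le j\le\ell),$$
with value zero at all other $j$.

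**Lemma 4.1.** *For every list $Z=Z_a$ and every vertex $v$, the vector $\mu_v^Z$ is a measure of mass at most 1. If $d(u,v)\le\delta$, then $\|\mu_u^Z-\mu_v^Z\|_1\le8\,\delta\ln(1/\delta)$.*

*Proof.* Work in the Hilbert space of $\mathbb R^\ell$-valued random variables under $P_{Z\cup\{u,v\}}$. Let $F_v$ be the $i$-th unit vector if $z_i$ is the first member of $Z$ in the part of $v$, and let $F_v=0$ if there is no such member. Define
$$(Q_jF)_i=\mathbf 1[i\le j]\cdot\mathbb E[F_i\mid\pi_j],\qquad Q_0=0 .$$
The $Q_j$ are orthogonal projections with nested ranges. The nonzero coordinates of $Q_jF_v$ are the nonzero numbers $\Pr[v\sim C\mid\pi_j]$, each placed at the first member of $C$. Thus $\varphi^Z_v(j)=\|Q_jF_v\|_2^2\le1$ and
$$\mu_v^Z(j)=\|(Q_j-Q_{j-1})F_v\|_2^2\ge0 .$$

Choose signs $\sigma_j$ with $\sigma_j(\mu_u^Z(j)-\mu_v^Z(j))\ge0$, and let $R=\sum_j\sigma_j(Q_j-Q_{j-1})$. Then
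$$\|\mu^Z_u-\mu^Z_v\|_1=\langle R(F_u+F_v),\,F_u-F_v\rangle .$$
Let $\Delta_1F=\mathbb E[F\mid\pi_1]$ and $\Delta_jF=\mathbb E[F\mid\pi_j]-\mathbb E[F\mid\pi_{j-1}]$ for $j>1$. The $i$-th coordinate of $RF$ is $\sum_j\sigma_{\max(i,j)}(\Delta_jF)_i$. So $RF$ is the last term of a martingale whose increments have the same Euclidean norms as the $\Delta_jF$.

Burkholder's inequality [Bur88] states that if the increments of one Hilbert-space-valued martingale are pointwise no larger in norm than those of another, then for $p\ge2$ its $L_p$ norm is at most $p-1$ times as large. This gives $\|RF\|_p\le(p-1)\|F\|_p$.

Pointwise, $F_u+F_v$ has norm at most 2. The vector $F_u-F_v$ has norm at most $\sqrt2$ and vanishes when $u\sim v$. Hölder's inequality with $p=\ln(1/\delta)\ge2$ bounds the inner product by
$$2(p-1)\cdot\sqrt2\,\delta^{1-1/p}\le2\sqrt2\,e\,\delta\ln(1/\delta)\le8\,\delta\ln(1/\delta).\qquad∎$$

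For retained $v$, let $\mu_v=\mu_v^{Z(v)}$. The last center of $Z(v)$ is within distance $\delta$ of $v$, so Jensen's inequality gives
$$|\mu_v|=\varphi_v(\ell(v))\ge(1-\delta)^2\ge1-2\delta. \tag{1}$$
Let $\rho$ be the shortest-path distance, possibly infinite, in the subgraph induced by the retained vertices, with edge lengths $d$. Then $\rho\ge d$, with equality on edges.

**Lemma 4.2.** *If $\rho(u,v)\le\delta$, then $\|\mu_u-\mu_v\|_1\le\tau/4$.*

*Proof.* By Lemma 3.1(2), a shortest $u$–$v$ path contains a vertex $x$ whose list $Z(x)$ is a prefix of both $Z(u)$ and $Z(v)$. The measures $\mu_x$ and $\mu_x^{Z(u)}$ agree up to index $\ell(x)$, so by (1) they differ by at most $2\delta$. Since $d(x,u)\le\delta$, Lemma 4.1 gives $\|\mu_x-\mu_u\|_1\le2\delta+8\delta\ln(1/\delta)$. The same holds for $v$, and the two bounds sum to at most $18\,\delta\ln(1/\delta)\le\tau/4$. ∎

Call a map between measures *nonexpansive* if it does not increase $\ell_1$ distances. We use a standard criterion (cf. [CT80]).

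**Lemma 4.3.** *Suppose that $\nu\ge\nu'$ implies $\Phi(\nu)\ge\Phi(\nu')$ and $|\Phi(\nu)|-|\Phi(\nu')|\le|\nu|-|\nu'|$. Then $\Phi$ is nonexpansive.*

*Proof.* Compare each of two measures with their pointwise minimum, and add the two bounds. ∎

For example, *removing the lowest $\alpha$ of the mass* replaces $\nu(j)$ by
$$\min\Big\{\nu(j),\ \Big(\sum_{i\le j}\nu(i)-\alpha\Big)_+\Big\}.$$
This map is monotone and leaves mass $(|\nu|-\alpha)_+$, so it is nonexpansive. The same holds for removing the highest $\alpha$.

Call an integer $j$ *interior* to $\nu$ if $\nu$ has positive mass at some point $\le j$ and at some point $\ge j$.

**Theorem 4.4.** *Let $(X,\rho)$ be a finite pseudometric space, with infinite distances allowed. For $x\in X$, let $\nu_x$ be a measure on $\{0,\dots,N_t-1\}$ with $1/5\le|\nu_x|\le1$. Suppose that $\|\nu_x-\nu_y\|_1\le\tau/4$ whenever $\rho(x,y)\le\delta$. Then there is a random map $J$ such that $J(x)$ is always interior to $\nu_x$, and for all $x,y$,*
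$$\Pr[J(x)\ne J(y)]\le O(\sqrt t\,\log t)\cdot\rho(x,y)/\delta .$$
*It can be sampled in expected polynomial time, up to a factor depending on $t$.*

*Proof of Lemma 3.4.* Let $\nu_v$ be $\mu_v$ after removing mass $3/4$ from the low end. By (1), $|\nu_v|\ge1/4-2\delta\ge1/5$. Lemmas 4.2 and 4.3 supply the other hypothesis of Theorem 4.4. If $j$ is interior to $\nu_v$, then $1\le j\le\ell(v)$ and $\varphi_v(j)>3/4$. Finally, $1/\delta=O(t\log t)$. ∎

## 5 Selecting Interior Points

We now prove Theorem 4.4.

### 5.1 One fold

Let $\nu$ be a measure of mass at most 1 on $\{0,\dots,2^b-1\}$. A *dyadic interval* of length $2^k$ is a set $\{i2^k,\dots,(i+1)2^k-1\}$.

For $0\le k\le b$, consider the dyadic intervals $I$ of length $2^{\max(k-1,0)}$ with $\nu(I)\ge\tau/4$. Let $A(\nu,k)$ be the set of their endpoints that are interior to $\nu$. Then
$$|A(\nu,k)|\le M:=8/\tau .$$

**Lemma 5.1.** *There is a nonexpansive map $\nu\mapsto\hat\nu$ into measures on $\{0,\dots,b\}$, with $|\hat\nu|=(|\nu|-2\tau)_+$, that has the following property. If $k$ is interior to $\hat\nu$, then some point $j$ belongs to $A(\nu',k)$ for every $\nu'$ with $\|\nu-\nu'\|_1\le\tau/4$.*

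*Proof.* Let mass travel up the binary tree of dyadic intervals, with each interval passing at most $\tau$ to its parent. Interval $I$ passes $g(I)=\min(\nu(I),\tau)$ and keeps the overflow
$$o(I)=\begin{cases}(\nu(I)-\tau)_+&\text{if }|I|=1,\\ (g(I_0)+g(I_1)-\tau)_+=g(I_0)+g(I_1)-g(I)&\text{if $I$ has halves }I_0,I_1.\end{cases}$$
Put $\nu^\circ(k)=\sum_{|I|=2^k}o(I)$. The map $\nu\mapsto\nu^\circ$ is monotone and $|\nu^\circ|=(|\nu|-\tau)_+$, so it is nonexpansive by Lemma 4.3. Obtain $\hat\nu$ from $\nu^\circ$ by removing the highest $\tau$ of the mass.

Suppose $k$ is interior to $\hat\nu$. Then some interval of length at most $2^k$ has positive overflow, and therefore has mass above $\tau$. So some dyadic interval of length exactly $2^k$ has mass above $\tau$. If $k=0$, this interval is a single point, and we take it as $j$.

If $k\ge1$, let $I$ be its heavier half, so $\nu(I)>\tau/2$. Since $\hat\nu$ has mass at a point $\ge k$, we have $\sum_{l\ge k}\nu^\circ(l)>\tau$. Let $I^*$ denote the whole domain. The overflows telescope and $g(I)\le g(I^*)$, so
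$$\tau<\sum_{l\ge k}\nu^\circ(l)=\sum_{|I'|=2^{k-1}}g(I')-g(I^*)\le\nu(I^*\setminus I).$$
Hence $\nu$ has mass above $\tau/2$ on one side of $I$. Let $j$ be the endpoint of $I$ on that side. Every $\nu'$ within $\tau/4$ of $\nu$ has mass above $\tau/4$ both in $I$ and on that side of $I$. Thus $j\in A(\nu',k)$. ∎

### 5.2 Undoing the folds

*Proof of Theorem 4.4.* Put $\nu_x^t=\nu_x$, and obtain $\nu_x^{i-1}$ from $\nu_x^i$ by Lemma 5.1. Then $\nu_x^i$ is a measure on $\{0,\dots,N_i-1\}$, and $\|\nu_x^i-\nu_y^i\|_1\le\tau/4$ whenever $\rho(x,y)\le\delta$. The measure $\nu_x^0$ lives on three points and has mass at least $1/5-2t\tau=2\tau$. So it has an atom larger than $\tau/4$.

For $i\ge1$, let $A_i(x,k)=A(\nu^i_x,k)$, and call $k$ *valid for $(x,i)$* if it is interior to $\nu_x^{i-1}$. For $i=0$, let $k$ be a dummy value that is always valid, and let $A_0(x,k)$ be the support of $\nu_x^0$. These lists have two properties.

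- Each $A_i(x,k)$ has at most $M$ elements, all interior to $\nu_x^i$.
- If $k$ is valid for $(x,i)$, then the lists $A_i(y,k)$ with $\rho(x,y)\le\delta$ have a common element.

*From lists to unit vectors.* We use exponential weights, as is common when turning a sparse cover into a random partition (cf. [CF25]). Fix $i$ and $k$, and define
$$s_x(j)=\min\Big\{1,\ \frac{\rho\big(x,\{y: j\notin A_i(y,k)\}\big)}{\delta}\Big\},\qquad w_x(j)=M^{s_x(j)}-1,$$
where the distance to the empty set is infinite. The vector $w_x$ is supported on $A_i(x,k)$. If $k$ is valid for $(x,i)$, then $s_x(j)=1$ for some $j$, so $\|w_x\|_2\ge M-1\ge\sqrt{2M}$. In that case put $\psi_x^{i,k}=w_x/\|w_x\|_2$.

Suppose $k$ is valid for both $(x,i)$ and $(y,i)$, and let $\lambda=\rho(x,y)/\delta$ be finite. Since $|s_x(j)-s_y(j)|\le\lambda$,
$$|w_x(j)-w_y(j)|\le\lambda\ln M\cdot(w_x(j)+w_y(j)+1).$$
At most $2M$ coordinates are nonzero in $w_x$ or $w_y$, so
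$$\|w_x-w_y\|_2\le3\lambda\ln M\cdot\max(\|w_x\|_2,\|w_y\|_2).$$
After normalizing,
$$\|\psi_x^{i,k}-\psi_y^{i,k}\|_2\le\kappa:=6\lambda\ln M. \tag{2}$$

*Combining the levels.* With $j_{-1}$ the dummy value, define
$$\Psi^i_x(j_0,\dots,j_i)=\prod_{l=0}^i\psi_x^{l,j_{l-1}}(j_l),$$
where the product is zero as soon as one factor is zero. This is well defined, because a nonzero $l$-th factor makes $j_l$ valid for $(x,l+1)$. Each $\Psi_x^i$ is a nonnegative unit vector.

By (2), summing over the last index gives
$$\langle\Psi_x^i,\Psi_y^i\rangle\ge(1-\kappa^2/2)\langle\Psi_x^{i-1},\Psi_y^{i-1}\rangle\ge\langle\Psi_x^{i-1},\Psi_y^{i-1}\rangle-\kappa^2/2,$$
where $\Psi^{-1}=1$. Hence $\|\Psi_x^t-\Psi_y^t\|_2\le\kappa\sqrt{t+1}$.

The squared entries of $\Psi^t_x$ form a probability distribution. Let $p_x$ be the marginal law of $j_t$. It is supported on points interior to $\nu_x$, and Cauchy–Schwarz gives
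$$\|p_x-p_y\|_1\le\|\Psi^t_x-\Psi^t_y\|_2\,\|\Psi^t_x+\Psi^t_y\|_2\le2\kappa\sqrt{t+1}.$$

*Sampling.* Apply Lemma 3.3 to the following round: draw $j\in\{0,\dots,N_t-1\}$ and $\theta\in[0,1]$ uniformly, and give $x$ the label $j$ if $p_x(j)>\theta$. Let $J(x)$ be the first label that $x$ receives. Here $p=1/N_t$ and $q(x,y)=\|p_x-p_y\|_1/N_t$, so
$$\Pr[J(x)\ne J(y)]\le12\sqrt{t+1}\,\ln M\cdot\rho(x,y)/\delta .$$
Since $M=80(t+1)$, this is the required bound. All vectors have dimension depending only on $t$, and polynomially many bits of precision suffice. ∎

## 6 A Lower Bound for All Algorithms

We prove Theorem 1.2 by building a finite gadget and composing it with a hard independent set instance.

### 6.1 The gadget

Let $m=2q+1\ge3$. Let $N$ be the least integer such that every 2-coloring of the $m$-subsets of $\{1,\dots,N\}$ has a monochromatic set of size $48q+1$. The Erdős–Rado bound on Ramsey numbers [ER52] gives $\log^*N=O(m)$.

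Let $\mathcal F$ be the set of all functions $f:\{\pm1\}^N\to\{\pm1\}$, and let $\mathrm{dist}(f,g)=\Pr_\omega[f(\omega)\ne g(\omega)]$ for uniform $\omega$. Let $\mathrm{lev}(f)$ be the least $j\ge0$ such that $f$ depends only on the first $j$ coordinates. For $0\le j<N$, call $f$ *$j$-odd* if negating all coordinates after the $j$-th always negates $f$.

A map $J:\mathcal F\to\{0,\dots,N\}$ is *proper* if $J(f)\le\mathrm{lev}(f)$ for all $f$, and $J(f)>j$ whenever $f$ is $j$-odd. For example, $\mathrm{lev}$ is proper.

**Lemma 6.1.** *If a random proper map satisfies $\Pr[J(f)\ne J(g)]\le L\cdot\mathrm{dist}(f,g)$ for all $f,g$, then $L\ge\sqrt m/48$.*

*Proof.* A constant function and the function $\omega_1$ always receive different values, so $L\ge2$.

Let $z\in\mathbb R^m$ be independent of $J$, with independent coordinates. Each coordinate is 0 with probability $1/2$ and is a standard Gaussian otherwise. For $S=\{s_1<\dots<s_m\}$, put
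$$f_{S,z}(\omega)=\mathrm{sign}\Big(\sum_iz_i\,\omega_{s_i}\Big),\qquad\mathrm{sign}(0)=1 .$$
If $z\ne0$, this function is almost surely $(s_1-1)$-odd, and then $s_1\le J(f_{S,z})\le s_m$.

*Step 1: a homogeneous set.* The interval $[s_1,s_m]$ is covered by the two families
$$[s_1,s_2],[s_3,s_4],\dots,[s_{m-2},s_{m-1}]\qquad\text{and}\qquad[s_2,s_3],[s_4,s_5],\dots,[s_{m-1},s_m].$$
The union of one family contains $J(f_{S,z})$ with probability at least $(1-2^{-m})/2\ge1/3$. Color $S$ by such a family, and take a monochromatic set of size $48q+1$.

Set aside its largest element if the color is the first family, and its smallest otherwise. Divide the rest into $q$ consecutive blocks, each consisting of 24 consecutive pairs. Form a random $S$ from the element set aside and one independent uniform pair per block.

Let $B_b$ be the interval spanned by block $b$, and let $I_b\subseteq B_b$ be the interval spanned by its chosen pair. Suppressing $S$ from the notation, define
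$$y_b(z)=\Pr_J[J(f_{S,z})\in I_b].$$
The coloring gives $\sum_b\mathbb E\,y_b(z)\ge1/3$.

*Step 2: each $y_b$ is sensitive to its own pair.* Let $z^{[b]}$ be $z$ with the two coordinates of block $b$ set to zero. The function $f_{S,z^{[b]}}$ does not depend on which pair is chosen in block $b$, and the 24 possible intervals $I_b$ are disjoint. Moreover, $z^{[b]}$ is distributed as $z$ conditioned on an event of probability $1/4$. Therefore
$$\mathbb E\,y_b(z^{[b]})\le\tfrac1{24}\Pr[J(f_{S,z^{[b]}})\in B_b]\le\tfrac16\Pr[J(f_{S,z})\in B_b].$$
The $B_b$ are disjoint, so $\sum_b\mathbb E|y_b(z)-y_b(z^{[b]})|\ge1/3-1/6=1/6$.

For each of the $2q$ paired coordinates $i$, let $b(i)$ be its block, and let $z^i$ be $z$ with coordinate $i$ set to zero. Put
$$\Gamma=\sum_i|y_{b(i)}(z)-y_{b(i)}(z^i)| .$$
Pass from $z$ to $z^{[b]}$ one coordinate at a time. The intermediate vector is distributed as $z$ conditioned on an event of probability $1/2$. The triangle inequality thus gives $1/6\le2\,\mathbb E\,\Gamma$, that is,
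$$\mathbb E\,\Gamma\ge1/12. \tag{3}$$

*Step 3: an upper bound on $\Gamma$.* Fix $S$ and the support $K$ of $z$, and let $k=|K|$. We claim that for $k\ge1$,
$$\mathbb E[\Gamma\mid S,K]\le2L/\sqrt k. \tag{4}$$
For $k=1$ this holds because $\Gamma\le1$. Let $k\ge2$, and regard $z$ as a standard Gaussian in $\mathbb R^K$, with density $\gamma_k$.

The function $f_{S,z}$ changes only when $z$ crosses one of the $2^{k-1}$ hyperplanes $W_\sigma=\{x:\langle\sigma,x\rangle=0\}$, where $\sigma\in\{\pm1\}^K$ is taken up to sign. A crossing at a point $x$ that lies on no other hyperplane changes a $2^{1-k}$ fraction of its values. Let $D_b(x)$ be the absolute jump of $y_b$ at such a point. The intervals $I_b$ are disjoint, so
$$\sum_bD_b(x)\le2L\cdot2^{1-k}. \tag{5}$$

Fix a paired coordinate $i\in K$ and all coordinates of $z$ other than $z_i$. Almost surely, the resulting line meets each $W_\sigma$ in a single point $x$, which has $x_i\neq0$ and lies on no other hyperplane. By the Gaussian tail bound, the segment from $z^i$ to $z$ contains $x$ with probability at most
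$$\tfrac12e^{-x_i^2/2}=\sqrt{\pi/2}\,\gamma_1(x_i).$$
Projecting $W_\sigma$ along coordinate $i$ multiplies surface measure by $1/\sqrt k$, for every $i$. Integrating over the other coordinates gives
$$\mathbb E\big[\,|y_{b(i)}(z)-y_{b(i)}(z^i)|\ \big|\ S,K\big]\le\sqrt{\frac{\pi}{2k}}\ \sum_\sigma\int_{W_\sigma}D_{b(i)}(x)\,\gamma_k(x)\,dx .$$
Now sum over $i$. Each block occurs at most twice, and $\int_{W_\sigma}\gamma_k=1/\sqrt{2\pi}$. By (5), the sum is at most
$$\sqrt{\frac\pi{2k}}\cdot2^{k-1}\cdot4L\,2^{1-k}\cdot\frac1{\sqrt{2\pi}}=\frac{2L}{\sqrt k},$$
which proves (4).

Finally, $\Gamma=0$ when $k=0$, and $k$ is binomial with parameters $m$ and $1/2$. Thus
$$\mathbb E\big[k^{-1/2}\,\mathbf 1[k\ge1]\big]\le\Big(\mathbb E\,\frac2{k+1}\Big)^{1/2}\le\frac2{\sqrt m}.$$
Combining (3) and (4) gives $1/12\le4L/\sqrt m$. ∎

The least $L$ achievable by a random proper map is the value of a finite linear program. Its dual gives the following.

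**Corollary 6.2.** *There are rational weights $c(f,g)\ge0$ on pairs of distinct functions such that $\sum c(f,g)\,\mathrm{dist}(f,g)=1$ and every proper $J$ satisfies*
$$\sum c(f,g)\,\mathbf 1[J(f)\ne J(g)]\ge\sqrt m/48 .$$

Distinct functions are at distance at least $2^{-N}$, so $\sum c(f,g)\le2^N$.

### 6.2 The reduction

Bansal and Khot [BK09] proved, assuming the UGC, that for every $\eta>0$ it is NP-hard to distinguish between the following two cases for an $n$-vertex graph $H$.

- **Yes:** $H$ has two disjoint independent sets, each of size at least $(1/2-\eta)n$.
- **No:** every independent set of $H$ has size at most $\eta n$.

Let $H^{\otimes l}$ be the graph on $V(H)^l$ in which two tuples are adjacent if they are adjacent in every coordinate. The next claim is a standard argument about such products (cf. [Tót14]).

**Claim 6.3.** *In the No case, every independent set of $H^{\otimes l}$ has density at most $l\eta$.*

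*Proof.* We induct on $l$; the case $l=1$ is the hypothesis. Let $A$ be independent, and let $A_v=\{w:(v,w)\in A\}\subseteq V(H)^{l-1}$. The members of $A_v$ with no neighbor in $A_v$ form an independent set, so such pairs $(v,w)$ have density at most $(l-1)\eta$.

For fixed $w$, consider the vertices $v$ for which $A_v$ contains both $w$ and a neighbor $w'$ of $w$. If two of them, $v$ and $v'$, were adjacent, then $(v,w')$ and $(v',w)$ would be adjacent members of $A$. So these vertices are independent in $H$, and the remaining pairs have density at most $\eta$. ∎

**Construction.** Take $\eta=1/(2N^2|\mathcal F|^2)$. For $f\in\mathcal F$ and $p\in V(H)^N$, write
$$[f,p]=(f,p_1,\dots,p_{\mathrm{lev}(f)}).$$

- The vertices of $G$ are the distinct tuples $[f,p]$.
- For every $p$ and every pair $f\ne g$, add capacity $c(f,g)/n^N$ between $[f,p]$ and $[g,p]$.
- Make $\{[f,p],[f,p']\}$ a demand pair if, for some $j$, the function $f$ is $j$-odd, $p_i=p_i'$ for all $i\le j$, and $p_ip_i'\in E(H)$ for all $i>j$.

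The two ends of a demand pair are distinct, since a $j$-odd function has level above $j$. For fixed $m$ the construction takes polynomial time.

To bound the treedepth, consider each prefix $(p_1,\dots,p_j)$. Arrange the vertices $(f,p_1,\dots,p_j)$ with $\mathrm{lev}(f)=j$ in a path, and hang it below the path of $(p_1,\dots,p_{j-1})$. The result is an elimination forest of depth $|\mathcal F|=2^{2^N}$.

*Proof of Theorem 1.2.* In the Yes case, shrink the two independent sets to equal size and color them $+1$ and $-1$. If $p_1,\dots,p_{\mathrm{lev}(f)}$ are all colored, put $[f,p]$ in one of two parts according to the value of $f$ on those colors. Otherwise make it a singleton. Adjacent colored vertices of $H$ have opposite colors, so the definition of $j$-odd makes this partition feasible.

A uniform $p$ has an uncolored coordinate with probability at most $2\eta N$. Conditioned on having none, its colors are uniform in $\{\pm1\}^N$. The cost is therefore at most
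$$\sum c(f,g)\big(\mathrm{dist}(f,g)+2\eta N\big)\le1+2\eta N2^N\le2 .$$

In the No case, take any feasible partition. For each $p$, define
$$J_p(f)=\min\{\mathrm{lev}(g):[g,p]\sim[f,p]\}.$$
Then $J_p(f)\le\mathrm{lev}(f)$, and $J_p(f)\ne J_p(g)$ implies $[f,p]\not\sim[g,p]$.

If $J_p$ is not proper, there are $j,f,g$ with $f$ $j$-odd, $\mathrm{lev}(g)\le j$, and $[f,p]\sim[g,p]$. Fix such $j,f,g$ and the prefix $p_1,\dots,p_j$. This determines the vertex $[g,p]$. The suffixes for which $[f,p]$ lies in its part form an independent set of $H^{\otimes(N-j)}$, because that part contains no demand pair.

By Claim 6.3 and a union bound over $j,f,g$, the map $J_p$ is improper for at most an $N|\mathcal F|^2\cdot N\eta=1/2$ fraction of the $p$. Corollary 6.2 now shows that the partition costs at least $\sqrt m/96$.

The gap between the two cases is $\sqrt m/192$. Given $r$, choose the largest odd $m$ with $2^{2^N}\le r$. Since $\log^*N=O(m)$, we have $m=\Omega(\log^*r)$. ∎

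## Appendix A. Computing the Forest and the Lift

### A.1 Proof of Lemma 3.1

We use three published results. A *layering* is a partition of the vertices into a sequence of layers such that every edge joins equal or consecutive layers.

- **Low-diameter partitions [KPR93].** Given a $K_h$-minor-free graph with edge lengths $d$, one can sample in polynomial time a partition whose parts have diameter at most $\delta$ in the shortest-path metric of the whole graph. Each edge $uv$ is cut with probability $O(h^3)\,d(u,v)/\delta$.
- **The structure theorem with polynomial bounds [GSW25].** Every $K_h$-minor-free graph is obtained by clique-sums from near-embeddable pieces. The Euler genus, the numbers of apex vertices and vortices, and the widths of the vortices are all $h^{O(1)}$. The decomposition can be found in time $2^{h^{O(1)}}|V|^{O(1)}$.
- **Layered treewidth [DMW17].** Such a piece, without its apex vertices, has a layering and a tree decomposition in which every bag meets every layer in $h^{O(1)}$ vertices. The layering is computed from the near-embedding by breadth-first search.

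The next two claims are quantitative forms of known fragility results [Dvo16, DS20]. We include proofs because the size of the bounds matters. For graphs of bounded treewidth only the second claim is needed.

**Claim A.1.** *For an integer $a\ge1$ and a vertex-weighted $K_h$-minor-free graph, one can delete at most a $1/a$ fraction of the weight and leave a graph of treewidth $a\,h^{O(1)}$.*

*Proof.* Root the tree of pieces, and assign each vertex to the highest piece that contains it. In each piece, consider the non-apex vertices assigned to it. Group them by layer number modulo $a$, and delete the lightest group.

The layered decomposition shows that cliques in a piece have size $h^{O(1)}$. Consider what survives of a piece, and set aside its apex vertices and the clique shared with its parent. Each remaining component meets fewer than $a$ layers and so has treewidth $a\,h^{O(1)}$. Restoring the vertices set aside adds $h^{O(1)}$, and clique-sums do not increase treewidth. ∎

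**Claim A.2.** *For an integer $b\ge1$ and a vertex-weighted graph of treewidth at most $k$, one can delete at most a $k/b$ fraction of the weight and find an elimination forest of depth at most $b^k$ for the rest.*

*Proof.* We induct on $k$; the case $k=0$ is trivial. Compute a tree decomposition of width at most $k$ in fixed-parameter time, and complete its bags to cliques, so that the graph becomes chordal. Take a breadth-first layering of each component.

Every layer has treewidth at most $k-1$. The first layer is a single vertex, and for any other layer, contracting the earlier ones gives a vertex adjacent to all of it. Also, the neighbors in layer $i-1$ of a component of layer $i$ form a clique. Otherwise two nonadjacent ones would be joined both through that component and through the layers before $i-1$, which gives a chordless cycle.

Delete the lightest residue class of layers modulo $b$, and apply induction to every component of every other layer. The deleted fraction is at most $1/b+(k-1)/b$. The surviving neighbors of a component in the previous layer form a clique, so they lie on one root path. Hang the forest of the component below the deepest of them, if there are any. The resulting depth is at most $(b-1)b^{k-1}$. ∎

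Now sample the partition of [KPR93] until the cut capacity is at most twice the bound on its expectation. Split the parts into connected components, and call these the clusters. Their $d$-diameter is at most $\delta$, by the triangle inequality.

Contract the clusters to obtain a $K_h$-minor-free graph, and weight each cluster by the capacity leaving it. The total weight is at most $(a/2)\,\mathrm{vol}(d)$ for an integer $a=O(h^3/\delta)$. Apply Claim A.1 to reach treewidth $k=a\,h^{O(1)}$, and then Claim A.2 with $b=ak$. Discard the deleted clusters, whose weight is at most $\mathrm{vol}(d)$, and let $T$ be the elimination forest.

The depth of $T$ is at most $D=(ak)^k=2^{(h/\delta)^{O(1)}}$. Since $1/\delta=O(t\log t)$,
$$\log^*D\le\max(\log^*h,\log^*t)+O(1),$$
where the $O(1)$ does not depend on $c_0$. For large $c_0$ the right side is at most $t$, and then $D<N_t$. ∎

### A.2 Proof of Lemma 3.2

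The forest depends on $d$, so we find the two together by the round-or-cut method. Identify a feasible partition of $V$ with its 0/1 pseudometric. For a number $B$, let $K_B$ be the convex hull of those of cost at most $B$.

Given a point $d$, first test that it is a pseudometric with values in $[0,1]$, that demand pairs are at distance 1, and that $\mathrm{vol}(d)\le B$. A failed test gives an inequality separating $d$ from $K_B$. If all tests pass, compute $T$ by Lemma 3.1 and solve the linear system for a lift. *Accept* $d$ if a lift exists.

The system has the form $Ay=\beta(d)$, $y\ge0$, where the matrix $A$ and the affine map $\beta$ have coefficients in $\{0,\pm1\}$. If it is infeasible, Farkas' lemma gives a vector $\xi$ with $\xi^\top A\ge0$ and $\xi^\top\beta(d)<0$. We may take $\xi$ to be a vertex of
$$\{\xi:\ \xi^\top A\ge0,\ \|\xi\|_\infty\le1\},$$
so its encoding length is $f(h)|V|^{O(1)}$, independently of $d$. Every feasible partition of $V$ has a lift along $T$. Hence the inequality $\xi^\top\beta(\cdot)\ge0$ holds on $K_B$ and separates $d$ from it.

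Until it accepts, this procedure is a separation oracle for $K_B$, and it accepts every point of $K_B$. In expected time $f(h)|I|^{O(1)}$, the ellipsoid method [GLS88] therefore either reaches an accepted point or certifies that $K_B$ is empty.

Try $B=0$, then the smallest positive capacity, and keep doubling until a point is accepted. This happens no later than the first $B\ge\mathrm{OPT}$, and that $B$ is at most $2\,\mathrm{OPT}$. ∎
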